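# Uniform random polygons are knotted

Claude

*Autonomous unpublished manuscript*

**Abstract.** Join $n$ independent uniform points of a cube in cyclic order. We prove that the resulting polygon has any given knot type with probability at most $\exp(-\sqrt n/(\log n)^{16})$ when $n$ is large. This proves the Frisch–Wasserman–Delbrück conjecture for uniform random polygons. The same bound holds for a random Hamiltonian cycle in *every* spatial embedding of $K_n$, and for the Petaluma and grid models.

## 1. Introduction

### Previous results

The Frisch–Wasserman–Delbrück conjecture says that a long random closed curve is knotted with probability tending to one. It is known for lattice polygons [SW, Pi], closed Gaussian and equilateral random walks [DPS, Di], and random diagrams [Ch]. Those proofs find small local knots, which are not expected when the edges are as long as the diameter of the curve.

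Even-Zohar, Hass, Linial and Nowik [EHLN] treated one such model. They proved that in the Petaluma model with $2n+1$ petals each knot type has probability at most $8n^{-1/10}$. Witte [Wi] proved the conjecture for grid diagrams. I know of no earlier superpolynomial bound in either model.

For Millett's *uniform random polygon* [Mi], whose vertices are independent uniform points of a cube, the conjecture is stated as open in [EHLN]. Recent work on polygons with independent vertices [GPS, KR] concerns hexagons, crossing statistics and experiments. The best asymptotic lower bound I know for the knotting probability is a small constant. It comes from the Conway–Gordon theorem [CG]: in every spatial $K_n$ with $n\ge 7$, at least $1/2520$ of the Hamiltonian cycles are knotted [BBFHL]. See [Hi] for an improvement of the constant.

### New results

We work in the piecewise linear category. Put
$$\varepsilon(n)=\exp\left(-\sqrt n/(\log n)^{16}\right).$$
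A *$k$-class* is an equivalence class of oriented knots under agreement of all rational Vassiliev invariants of order at most $k$.

**Theorem 1.** There is an absolute constant $n_0$ such that the following holds for $n\ge n_0$. Let $\gamma$ be one of these random knots:

- (a) a uniformly random oriented Hamiltonian cycle in an arbitrary spatial embedding of $K_n$;
- (b) the same for $K_{n/2,n/2}$, with $n$ even;
- (c) the Petaluma knot with $n$ petals, with $n$ odd.

Then every knot type has probability at most $\varepsilon(n)$, even if knots are identified with their reverses and mirror images. In fact, for $k=\lceil(\log n)^2\rceil$, every $k$-class has probability at most $\varepsilon(n)/4$.

Thus in every large spatial $K_n$ almost all Hamiltonian cycles are knotted, and they realize at least $1/\varepsilon(n)$ knot types.

**Corollary 2.** Let $n\ge n_0$, and let $X_1,\dots,X_n$ be exchangeable random points of $\mathbb R^3$, almost surely with no four coplanar. Then the closed polygon $X_1\cdots X_n$ has any given knot type with probability at most $\varepsilon(n)$.

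This covers independent points with any density, such as uniform points of a cube or Gaussian points. It also covers uniform points of a sphere.

**Corollary 3.** If $2q\ge n_0$, the $q\times q$ grid knot given by two independent uniform permutations has any given type with probability at most $\varepsilon(2q)$.

I do not claim that the rate is sharp, and exponential decay is not proved here. In Corollary 2 the unknot has probability at least $1/n!$, since a polygon whose vertices are ordered by height is trivial.

### Method

Morishita and Nikkuni [MN] sum Conway–Gordon identities over the small subgraphs of $K_n$. This turns forced linking into a formula for the *mean* of the Conway coefficient $a_2$ over Hamiltonian knots. We take up their setting and control the *distribution* of many invariants at once.

Averaging a Conway–Gordon congruence shows that certain linking matrices have linear rank (§5). High rank lets us resample the knot inside a family with a prescribed linking pattern (§4). On that family, Vassiliev invariants are polynomials whose leading terms are determined by linking numbers (§2). These leading terms force all joint level sets to be small (§3).

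## 2. Vassiliev invariants on bracelets

A knot invariant $\nu$ extends to singular knots by $\nu(\times)=\nu(+)-\nu(-)$. It has order at most $k$ if it vanishes whenever there are more than $k$ double points. Its value on a knot with exactly $k$ double points then depends only on the chord diagram. This function $W$ of chord diagrams is its *weight system*. Call $W$ *primitive* if it vanishes on connected sums of two nonempty diagrams.

Dasbach [Da] proved that the dimension of the space of primitive weight systems of degree $k$ grows faster than $e^{c\sqrt k}$ for every $c<\pi\sqrt{2/3}$. By Kontsevich's theorem ([Ko]; see [BN, §2]), every rational weight system comes from a rational invariant. We use the following consequence.

**Fact 4.** For all large $k$ there are at least $e^{\sqrt k}$ rational invariants of order $k$ whose weight systems are primitive and linearly independent.

A *bracelet with $m$ rings* consists of an oriented knot, disjoint subarcs $A_1^0,\dots,A_m^0$, and for each $i$ a detour $A_i^1$ with the same endpoints as $A_i^0$. The detours are disjoint embedded arcs, and $A_i^1$ meets the knot only within $A_i^0$.

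For $x\in\{0,1\}^m$, let $\gamma_x$ be the knot that uses the arcs $A_i^{x_i}$. The $i$th *ring* is the 1-cycle $C_i=A_i^1-A_i^0$, and we put $L_{ij}=\operatorname{lk}(C_i,C_j)$ for $i\neq j$. A set $\mu$ of disjoint pairs of rings defines a chord diagram $D_\mu$, using the cyclic order of the rings.

We identify functions on $\{0,1\}^m$ with multilinear polynomials. The degree bound in the next lemma is due to Goussarov [Go]; see also Bar-Natan [BN]. For $k=2$ the formula is the $D_4$ lemma of spatial graph theory [TY, Fo].

**Lemma 5.** Let $\nu$ have order at most $k$ and weight system $W$. Then $x\mapsto\nu(\gamma_x)$ has degree at most $2k$, and its part of degree $2k$ is
$$\sum_{|\mu|=k}W(D_\mu)\prod_{\{i,j\}\in\mu}L_{ij}x_ix_j .$$

*Proof.* After a small perturbation, the two arcs of each ring meet only at their endpoints. This changes no knot type and no $L_{ij}$.

Allow a bracelet $B$ with $u$ rings to have $s$ double points, all away from the rings. Put
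$$\delta(B)=\sum_x(-1)^{u-|x|}\nu(\gamma_x).$$
If $u>2(k-s)$, put $\delta'(B)=0$. If $u=2(k-s)$, put
$$\delta'(B)=\sum_\mu W(D_{B,\mu})\prod_{\{i,j\}\in\mu}L_{ij}.$$
Here $\mu$ runs over the perfect matchings of the rings, and $D_{B,\mu}$ has the chords of $\mu$ and those of the double points.

We show that $\delta=\delta'$ whenever $u\ge2(k-s)$, by downward induction on $s$. This is immediate if $s>k$, or if $s=k$ and $u=0$. Otherwise $u\ge1$.

Let $B_+$ and $B_-$ differ by a crossing change. If the crossing is between the two arcs of one ring, neither $\delta$ nor $\delta'$ changes. In the remaining cases, form $B_\times$ by making the crossing a double point and deleting the other arc of each ring involved.

- Suppose the crossing is between $A_i^a$ and $A_j^b$ with $i\ne j$. Then $\delta(B_+)-\delta(B_-)=(-1)^{a+b}\delta(B_\times)$. Since $L_{ij}$ changes by $(-1)^{a+b}$, the same identity holds for $\delta'$. The induction hypothesis applies to $B_\times$, which has $u-2$ rings and $s+1$ double points.
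- Otherwise no $L_{ij}$ changes, and $B_\times$ has at least $u-1>2(k-s-1)$ rings. Hence $\delta(B_+)-\delta(B_-)=\pm\delta(B_\times)=0$.

So $\delta-\delta'$ is invariant under crossing changes. By crossing changes and isotopy we can make one ring bound a disc whose interior misses the bracelet. Then $\delta=\delta'=0$, which completes the induction.

Finally, the coefficient of $\prod_{i\in S}x_i$ in $\nu(\gamma_x)$ is $\delta$ of the bracelet that keeps only the detours in $S$. Apply the case $s=0$. ∎

## 3. Bracelets with prescribed linking

In §§3–4, fix $k\ge2$ and rational invariants $\nu_1,\dots,\nu_r$ of order $k$ with linearly independent primitive weight systems $W_1,\dots,W_r$. Put
$$N=16k^2,\qquad \tau=2^{kN^3},\qquad Q=\tau^{4k^2+1}.$$

Given based chord diagrams $\Delta_1,\dots,\Delta_r$ and a set $G\subseteq\{1,\dots,r\}$, define $\Gamma(G,t)$ as follows. Place the diagrams $\Delta_p$, $p\in G$, in order on disjoint arcs of a circle. Then replace each chord by a *bundle* of $t$ parallel, noncrossing chords. The chords coming from $\Delta_p$ form *piece* $p$.

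**Proposition 6.** There are nonempty diagrams $\Delta_1,\dots,\Delta_r$, each with at most $k$ chords, with the following property. Suppose the rings of a bracelet correspond, in cyclic order, to the chord endpoints of some $\Gamma(G,N)$. Suppose also that, for some integer $\kappa\ge1$,

- $L_{ii'}/\kappa$ is an odd integer when $ii'$ is a chord;
- $L_{ii'}/\kappa\in Q\mathbb Z$ for all other pairs.

Then each $k$-class contains $\gamma_x$ for at most a fraction $2^{-|G|}$ of the vectors $x$.

We first prove a variant of the $\mathfrak{sl}_2$ argument for Sperner's theorem, in the style of Stanley and Proctor.

**Lemma 7.** Let $H$ be $\mathbb Z[u_1,u_1',\dots,u_N,u_N']$ modulo the squares of all the variables, and let $Y=\sum_c u_cu_c'$. For $a\ge1$, the group $H/Y^aH$ has rank at most $(2a/\sqrt N)4^N$. Its torsion is killed by a positive integer less than $2^{aN^3}$.

*Proof.* Regard $Y$ as a multiplication operator, and let $Y^*$ be its transpose in the monomial basis. The commutator $[Y,Y^*]$ multiplies monomials of degree $d$ by $d-N$. So $H\otimes\mathbb Q$ is an $\mathfrak{sl}_2$-module with highest weights at most $N$. Its number of irreducible summands is the total dimension of the weight spaces $0$ and $1$, namely
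$$\binom{2N}{N}+\binom{2N}{N+1}\le \frac{2\cdot4^N}{\sqrt N}.$$
On each summand the cokernel of $Y^a$ has dimension at most $a$. This gives the rank bound.

Let $T=Y^a(Y^*)^a$. On a summand of highest weight $h$, each nonzero eigenvalue of $T$ is a product of $a$ integers $i(h-i+1)$ with $1\le i\le h$. In all there are at most $(N+1)^2$ distinct nonzero eigenvalues. Since $N\ge64$, their product $\Pi$ satisfies
$$\Pi\le N^{2a(N+1)^2}<2^{aN^3}.$$
Suppose $z\in H$ is torsion modulo $Y^aH$. Then $z$ lies in the rational image of $Y^a$, which equals that of the symmetric matrix $T$. Hence $\prod_\lambda(T-\lambda)z=0$, where $\lambda$ runs over the distinct nonzero eigenvalues. Expanding gives $\Pi z\in TH\subseteq Y^aH$. ∎

*Proof of Proposition 6.* Let $R=\mathbb Z_{(2)}$ be the ring of rationals with odd denominator, and let $|\cdot|_2$ be the 2-adic absolute value.

**Step 1: choosing the diagrams.** Fix a based diagram $\mathcal D$ that contains every $k$-chord diagram, for example a connected sum of all of them. Let $\beta=(\beta_e)$ run over the nonnegative integer vectors indexed by the chords of $\mathcal D$ with $\sum_e\beta_e=k$. Write $\|\beta\|$ for the Euclidean norm. Form $\mathcal D(\beta)$ by replacing each chord $e$ by $\beta_e$ parallel chords, and put
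$$g_{j\beta}=W_j(\mathcal D(\beta))\Big/\prod_e\beta_e!\,.$$

Every $k$-chord diagram is $\mathcal D(\beta)$ for some $0$–$1$ vector $\beta$, so the matrix $(g_{j\beta})$ has rank $r$. Choose columns $\alpha_1,\dots,\alpha_r$ maximizing
$$|\det(g_{j\alpha_p})|_2\cdot\tau^{\sum_p\|\alpha_p\|^2}.$$
(Quadratic weights of this kind go back to Behrend and Strassen.) Replace the $\nu_j$ by rational linear combinations so that $(g_{j\alpha_p})$ is the identity matrix. This multiplies all maximal minors by one constant, so the choice is still maximal.

Replacing column $\alpha_j$ by $\beta$ gives the determinant $g_{j\beta}$. Maximality therefore says that
$$\tau^{\|\alpha_j\|^2-\|\beta\|^2}g_{j\beta}\in R. \tag{1}$$
In particular,
$$\tau^{\|\alpha_j\|^2}W_j(D)\in R\quad\text{for every $k$-chord diagram }D. \tag{2}$$
Let $\Delta_p$ be the subdiagram of $\mathcal D$ on the support of $\alpha_p$.

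**Step 2: passing to leading terms.** Take a bracelet as in the statement, with $m$ rings. Put $\lambda_{ii'}=L_{ii'}/\kappa$, and let
$$A=R[x_1,\dots,x_m]/(x_1^2,\dots,x_m^2),\qquad A_{\mathbb Q}=A\otimes\mathbb Q,$$
$$f_j=\sum_{|\mu|=k}W_j(D_\mu)\prod_{\{i,i'\}\in\mu}\lambda_{ii'}x_ix_{i'}\in A_{\mathbb Q}.$$

Let $Z$ be the set of $x$ for which $\gamma_x$ lies in a given $k$-class. We use the standard Hilbert function bound of the polynomial method. Filter the algebra of functions $Z\to\mathbb Q$ by polynomial degree. The associated graded algebra has dimension $|Z|$ and is generated by the $x_i$. In it $x_i^2=0$, because $x_i^2=x_i$ on $Z$. Also $f_j=0$, by Lemma 5, because $\nu_j(\gamma_x)$ is constant on $Z$. Therefore
$$|Z|\le\dim A_{\mathbb Q}/(f_j:j\in G). \tag{3}$$

**Step 3: rescaling.** The bundles are indexed by pairs $(p,e)$ with $p\in G$ and $\alpha_{p,e}>0$. Put
$$Y_{p,e}=\sum_{ii'\text{ in bundle }(p,e)}x_ix_{i'},\qquad s_{p,e}=\frac{\|\alpha_p\|^2}{k}-2\alpha_{p,e}\ \ge-2k.$$
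For each chord $ii'$ in bundle $(p,e)$, multiply one of its two variables by $\tau^{s_{p,e}}/\lambda_{ii'}$. Since $\tau^{1/k}$ is an integer, this defines an automorphism $\theta$ of $A_{\mathbb Q}$.

Write $Y_p^\beta=\prod_eY_{p,e}^{\beta_e}$ and $F_j=\tau^{\|\alpha_j\|^2}\theta(f_j)$. We claim that
$$F_j\in Y_j^{\alpha_j}+\tau A\qquad(j\in G). \tag{4}$$

First consider a term $\mu$ containing a pair that is not a chord. Its product of $\lambda$'s is divisible by $Q$. The map $\theta$ contributes at most $2k$ factors, each in $\tau^{-2k}R$. By (2), this term of $F_j$ lies in $Q\tau^{-4k^2}A=\tau A$.

Next suppose that $\mu$ consists of chords. If it meets two pieces, then $D_\mu$ is a connected sum and $W_j(D_\mu)=0$. Otherwise it lies in one piece $p$ and takes $\beta_e$ chords from each bundle $(p,e)$, so $D_\mu=\mathcal D(\beta)$. The monomials of all such $\mu$ sum to $Y_p^\beta/\prod_e\beta_e!$. Moreover,
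$$\sum_e\beta_es_{p,e}=\|\beta-\alpha_p\|^2-\|\beta\|^2.$$
These terms therefore contribute
$$\sum_{p\in G}\ \sum_{\operatorname{supp}\beta\subseteq\operatorname{supp}\alpha_p}\left(\tau^{\|\alpha_j\|^2-\|\beta\|^2}g_{j\beta}\right)\tau^{\|\beta-\alpha_p\|^2}\,Y_p^\beta$$
to $F_j$. By (1), the summands with $\beta\ne\alpha_p$ lie in $\tau A$. Since $(g_{j\alpha_p})$ is the identity, the others sum to $Y_j^{\alpha_j}$. This proves (4).

**Step 4: comparing ranks.** Let
$$M_0=A/(Y_j^{\alpha_j}:j\in G),\qquad M_1=A/(F_j:j\in G).$$
On the variables of piece $j$, multiplication by $Y_j^{\alpha_j}$ is a tensor product of the maps in Lemma 7. Put each factor in Smith normal form. In the resulting diagonal matrix, the fraction of diagonal entries that vanish is at most
$$\sum_e 2\alpha_{j,e}/\sqrt N=1/2.$$
Every nonzero diagonal entry has 2-adic valuation less than $kN^3$.

The module $M_0$ is the tensor product over $j\in G$ of the cokernels of these maps. So it is the direct sum of $R^d$, with $d\le2^{m-|G|}$, and of cyclic groups of order less than $\tau$. Thus $M_0/\tau M_0$ has exactly $d$ cyclic summands of order $\tau$.

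By (4), $M_1/\tau M_1=M_0/\tau M_0$. Hence $M_1$ has rank at most $d$. That rank equals the right side of (3), because $\theta$ is an automorphism. So $|Z|\le 2^{m-|G|}$. ∎

## 4. From high rank to prescribed linking

Let $\Gamma=\Gamma(\{1,\dots,r\},8N)$, built from the diagrams of Proposition 6. From now on $m$ is its number of chord endpoints, so
$$16Nr\le m\le16Nkr.$$

**Proposition 8.** Let a bracelet have $m\ell$ rings, divided into $m$ blocks of $\ell$ consecutive rings. Index the blocks, in cyclic order, by the endpoints of $\Gamma$. Suppose that the linking matrix between any two distinct blocks $a,b$ is $\kappa\Lambda_{ab}$, where $\kappa\ge1$ is a fixed integer and $\Lambda_{ab}$ is an integer matrix. Suppose also that
$$\operatorname{rank}_{\mathbb F_2}\Lambda_{bb'}\ge2m\log_2Q+2\quad\text{for every chord }bb'\text{ of }\Gamma.$$
Then, for uniform $\omega\in\{0,1\}^{m\ell}$, the knot $\gamma_\omega$ lies in any given $k$-class with probability at most $(3/4)^r$.

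*Proof.* For each block $b$ we choose two random settings $\omega_b^0,\omega_b^1\in\{0,1\}^\ell$, and put $d_b=\omega_b^1-\omega_b^0\in\mathbb Z^\ell$. We treat the chords of $\Gamma$ one at a time, piece by piece.

At the chord $bb'$, partition $\{0,1\}^\ell$ into the fibres of the map
$$\xi\mapsto\left(d_a^{\mathsf T}\Lambda_{ab}\,\xi\bmod Q\right)_a,$$
where $a$ runs over the endpoints of earlier chords. There are at most $Q^m$ fibres. Choose $\omega_b^0$ uniformly in $\{0,1\}^\ell$, and then $\omega_b^1$ uniformly in the same fibre. Do the same for $b'$, independently.

Given the earlier chords, both $\omega_b^0$ and $\omega_b^1$ are uniform. Hence $(\omega_b^{x_b})_b$ is uniform for each fixed $x\in\{0,1\}^m$. We may therefore sample $\omega$ by making all these choices and then taking $x$ uniformly.

The two settings of each block give two arcs, and these form a new bracelet with $m$ rings. Its linking numbers are $\kappa\,d_a^{\mathsf T}\Lambda_{ab}d_b$. By construction they lie in $\kappa Q\mathbb Z$ unless $ab$ is a chord.

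Call a chord $bb'$ *odd* if $d_b^{\mathsf T}\Lambda_{bb'}d_{b'}$ is odd. We claim that this has probability at least $1/4$, given the earlier chords. The argument is that of Lindsey's lemma. Let $\rho$ be the rank of $\Lambda_{bb'}$ over $\mathbb F_2$. The matrix
$$\left((-1)^{\xi^{\mathsf T}\Lambda_{bb'}\eta}\right)_{\xi,\eta\in\mathbb F_2^\ell}$$
has operator norm $2^{\ell-\rho/2}$. Indeed, up to reordering it is the tensor product of a Hadamard matrix of order $2^\rho$ with an all-ones matrix.

So, given $\omega_b^0$ and $\omega_{b'}^0$ in fibres $F$ and $F'$, the mean of $(-1)^{d_b^{\mathsf T}\Lambda_{bb'}d_{b'}}$ has absolute value at most $2^{\ell-\rho/2}/\sqrt{|F||F'|}$. Averaging and using Cauchy–Schwarz, its overall mean has absolute value at most
$$2^{-\rho/2}\sum_F\sqrt{|F|/2^\ell}\,\sum_{F'}\sqrt{|F'|/2^\ell}\ \le\ 2^{-\rho/2}Q^m\ \le\ \tfrac12 .$$
This proves the claim.

The number of odd chords in a bundle thus dominates a binomial variable with parameters $8N$ and $1/4$. By Chernoff's bound it is less than $N$ with probability at most $e^{-N/4}$.

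Let $G$ be the set of pieces in which every bundle has at least $N$ odd chords. Given the earlier pieces, each piece belongs to $G$ with probability at least $1-ke^{-N/4}\ge1/2$. Hence
$$\mathbb E\,2^{-|G|}\le(3/4)^r.$$

Keep $N$ odd chords from every bundle of every piece in $G$, and condition on the coordinates $x_b$ at all other endpoints. What remains is a bracelet satisfying the hypotheses of Proposition 6. So the given $k$-class has conditional probability at most $2^{-|G|}$. Taking expectations finishes the proof. ∎

## 5. An averaged Conway–Gordon theorem

In this section all matrices are over $\mathbb F_2$. Let $U$ and $V$ be disjoint finite sets, whose elements we call *hubs* and *leaves*.

A *crossing function* assigns a value $M_{ab|cd}(v,w)\in\mathbb F_2$ to distinct hubs $a,b,c,d$ and distinct leaves $v,w$. We require that for any four distinct hubs the function
$$S=M_{ab|cd}+M_{ac|bd}+M_{ad|bc}$$
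satisfies
$$\sum_{v,w\in P,\ v\ne w}S(v,w)=1\quad\text{for every set $P$ of three leaves.} \tag{5}$$
The sum is over the six ordered pairs.

**Example A.** Take a generic projection of a spatial complete bipartite graph on $U$ and $V$. Let $M_{ab|cd}(v,w)$ be the parity of the number of crossings at which the path $avb$ passes over the path $cwd$.

In $S(v,w)$, crossings involving the edge $av$ cancel in pairs. What remains counts the crossings of $iv$ over $jw$ for distinct $i,j\in\{b,c,d\}$. So the sum in (5) counts all crossings between disjoint edges in a drawing of $K_{3,3}$. This number is odd, by van Kampen's theorem [vK]. Here (5) is a form of the Conway–Gordon–Sachs congruence for $K_{4,4}$.

**Example B.** Let $V\subset\mathbb R$, and let $M_{ab|cd}(v,w)$ be the indicator $[v>w]$, whatever the hubs. Then $S=M$, and the sum in (5) is $3\equiv1$.

A *square* is a tuple $(a,b;v,v')$ of two distinct hubs and two distinct leaves. For disjoint squares $q=(a,b;v,v')$ and $q'=(c,d;w,w')$, put
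$$\lambda(q,q')=\sum_{y\in\{v,v'\}}\ \sum_{z\in\{w,w'\}}M_{ab|cd}(y,z).$$
In Example A this is the linking number, modulo 2, of two 4-cycles.

**Proposition 9.** There are absolute constants $c_0>0$ and $\ell_0$ with the following property. Let $\ell\ge\ell_0$ and $|U|,|V|\ge7\ell$, and fix any crossing function. Choose pairwise disjoint squares $q_1,\dots,q_\ell,q_1',\dots,q_\ell'$ uniformly at random. Then
$$\mathbb P\left(\operatorname{rank}\big(\lambda(q_i,q_j')\big)_{i,j}<\ell/300\right)\le e^{-c_0\ell}.$$

*Proof.* **Step 1: four hubs.** This step adapts de Caen's rank bound for tournament matrices, which Fulek and Kynčl [FK] applied to drawings of $K_{3,t}$.

Fix four hubs and a set $V_0$ of $2\ell$ leaves. Choose disjoint $I,J\subset V_0$, possibly empty, with $S[I,J]$ invertible and with $\rho=|I|=|J|$ maximal. We claim that $\rho\ge(\ell-1)/2$.

We may assume that $V'=V_0\setminus(I\cup J)$ is nonempty. Define a matrix on $V'\times V'$ by
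$$T(v,w)=S[v,J]\,S[I,J]^{-1}S[I,w].$$
It has rank at most $\rho$. For $v\ne w$ we have $T(v,w)=S(v,w)$, since otherwise $S[I\cup\{v\},J\cup\{w\}]$ would be invertible.

Fix $z\in V'$. Put $g(z)=1$, and $g(v)=S(z,v)+S(v,z)$ for $v\ne z$. By (5),
$$T+T^{\mathsf T}=\mathrm{Id}+\big(1+g(v)+g(w)\big)_{v,w\in V'}.$$
The last matrix has rank at most 2. So $2\ell-2\rho\le2\rho+2$, which proves the claim.

Pass to an invertible submatrix, so that $\rho=\lfloor\ell/2\rfloor$. Split $V_0$ uniformly into sets $V_1,V_2$ of size $\ell$. Reveal $I_1=I\cap V_1$, and choose $J_1\subseteq J$ with $S[I_1,J_1]$ invertible. Each element of $J_1$ lies in $V_2$ with conditional probability at least $(\ell-\rho)/(2\ell-\rho)\ge1/3$. Therefore
$$\mathbb E\operatorname{rank}S[V_1,V_2]\ge\mathbb E|J_1\cap V_2|\ge\rho/6\ge(\ell-1)/12.$$

Now choose the four hubs and $V_0$ at random as well. The three summands of $S[V_1,V_2]$ then have the same distribution, so
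$$\mathbb E\operatorname{rank}M_{ab|cd}[V_1,V_2]\ge(\ell-1)/36.$$

A *fan* is a sequence of squares $(a,b;v_0,v_i)$, $1\le i\le\ell$, with $v_0,\dots,v_\ell$ distinct. Its $\lambda$-matrix with a disjoint fan $(c,d;w_0,w_j)$ differs from $(M_{ab|cd}(v_i,w_j))_{i,j\ge1}$ by a matrix of rank at most 2. So the $\lambda$-matrix of two uniformly random disjoint fans has expected rank at least $(\ell-1)/36-2$.

**Step 2: replacing fans by disjoint squares.** This is a correlation gap argument, as used for submodular functions. Place two fans $(\phi_i),(\phi_j')$ and the two sequences $(q_i),(q_j')$ uniformly at random, with the four families mutually disjoint. There is room because $|U|,|V|\ge7\ell$.

Identify a square $q$ disjoint from the second fan with the vector $(\lambda(q,\phi'_j))_j$. Let $E_i$ be the span of $q_1,\dots,q_i$. Given $(\phi'_j)$ and $q_1,\dots,q_{i-1}$, each of $q_i$ and $\phi_i$ is a uniform square on the remaining elements. Hence
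$$\mathbb E\dim E_\ell=\sum_i\mathbb P(\phi_i\notin E_{i-1})\ge\sum_i\mathbb P(\phi_i\notin E_\ell)\ge\mathbb E\dim\operatorname{span}(\phi_i)-\mathbb E\dim E_\ell.$$
So replacing $(\phi_i)$ by $(q_i)$ loses at most a factor of 2 in expected rank. The same argument for columns, with rows $(q_i)$, replaces $(\phi_j')$ by $(q_j')$. For large $\ell$ we obtain
$$\mathbb E\operatorname{rank}\big(\lambda(q_i,q'_j)\big)\ge\frac14\left(\frac{\ell-1}{36}-2\right)\ge\frac{\ell}{150}.$$

**Step 3: concentration.** Reveal the $8\ell$ entries of the squares $q_i,q_j'$ one at a time. Two possible values of the next entry are coupled by transposing them. This alters at most two squares, so it changes the rank by at most 2. The Doob martingale of the rank therefore has increments at most 2 in absolute value. Azuma's inequality bounds the probability in the statement by $\exp(-(\ell/300)^2/(64\ell))$. ∎

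## 6. Proofs of the main results

*Proof of Theorem 1.* Let $n$ be large, and put
$$k=\lceil(\log n)^2\rceil,\qquad r=\left\lceil4\sqrt n/(\log n)^{16}\right\rceil.$$
Since $r\le n\le e^{\sqrt k}$, Fact 4 supplies the invariants needed in §3. Take $\Gamma$ and $m$ from §4, and put $\ell=\lfloor n/(6m)\rfloor$. With absolute implied constants,
$$m=O\left(\sqrt n\,(\log n)^{-10}\right),\qquad \log_2Q=O\left((\log n)^{18}\right),\qquad \ell=\Omega\left(\sqrt n\,(\log n)^{10}\right).$$
So for large $n$ we have $\ell\ge\ell_0$, $\lfloor n/2\rfloor\ge7\ell$, and
$$\ell/300\ge2m\log_2Q+2. \tag{6}$$
In each model we now construct a random bracelet with $m\ell$ rings, grouped into $m$ consecutive blocks.

**Models (a) and (b).** Generate the cycle from a uniformly random ordering $z_1,\dots,z_n$ of the vertices, alternating between the two sides in case (b). Condition on the set $U$ of vertices in odd positions and the set $V$ of those in even positions. The orderings of $U$ and $V$ are then independent and uniform.

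For $0\le t<m\ell$, let *switch $t$* exchange $z_{6t+2}$ and $z_{6t+4}$. It changes only the path from $z_{6t+1}$ to $z_{6t+5}$. These paths use disjoint sets of vertices, so the switches define a bracelet.

Modulo 2 the edges at $z_{6t+3}$ cancel, and ring $t$ is the 4-cycle given by the square
$$(z_{6t+1},z_{6t+5};\,z_{6t+2},z_{6t+4}).$$
Take $\kappa=1$. For any two blocks, $\Lambda_{bb'}\bmod2$ is distributed as the matrix in Proposition 9 for Example A.

**Model (c).** In a petal diagram, $n$ straight strands pass through one point. Number them in order of travel. Their heights form a uniform permutation. Up to rotation and reflection, strand $i$ has direction $i(\pi+\pi/n)$. So for $i<j$, a crossing of strand $i$ over strand $j$ has sign $(-1)^{i+j}$, up to one global sign.

Keep the tips of the petals at height 0. For $0\le t<m\ell$, let switch $t$ exchange the heights of strands $6t+1$ and $6t+2$. This defines a bracelet: arcs belonging to different switches, or to the unchanged part, can cross in projection only at the centre, where their heights differ.

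Consider switches $t<t'$ with heights $(v,v')$ and $(w,w')$. The signed number of crossings of the first arc over the second is $\pm\Theta$, where
$$\Theta=[v>w]-[v'>w]-[v>w']+[v'>w'].$$
Applying either switch negates $\Theta$, so the two rings have linking number $\pm4\Theta$. Take $\kappa=4$, and attach random dummy hubs to the pairs of heights. Then $\Lambda_{bb'}\bmod 2$ is distributed as the matrix in Proposition 9 for Example B.

**Conclusion.** In each model, applying a fixed set of switches preserves the distribution of the random ordering. So $\gamma$ has the law of $\gamma_\omega$, where we first choose the bracelet and then choose $\omega$ uniformly.

By Proposition 9 and (6), the bracelet satisfies the hypotheses of Proposition 8 except with probability at most $me^{-c_0\ell}$. Every $k$-class therefore has probability at most
$$(3/4)^r+me^{-c_0\ell}.$$
Since $4\log(4/3)>1$, this is at most $\varepsilon(n)/4$ for large $n$. None of the thresholds depends on the embedding. A knot, its reverse and their mirror images lie in at most four $k$-classes, which gives the statement about knot types. ∎

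*Proof of Corollary 2.* Reordering the points by an independent uniform permutation does not change their law. Condition on the points before this reordering. As no four are coplanar, the segments between them form a spatial $K_n$, and the reordered polygon is a uniform Hamiltonian cycle in it. Apply Theorem 1(a). ∎

*Proof of Corollary 3.* Place the $q$ columns of the grid at height 1 and the $q$ rows at height 0. Join each column to each row by a unit segment at their crossing. Contracting every row and every column to a point gives a spatial $K_{q,q}$.

The grid knot visits columns and rows alternately, in two independent uniform orders, and meets each in a single arc. The contraction therefore takes it to a uniform Hamiltonian cycle of the same knot type. Apply Theorem 1(b). ∎
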